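\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\ep{\varepsilon}
\def\hz{\hat\zeta}
\def\one{\mathbf 1}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\gs{{\rm gs}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The quenched complexity of local maxima of spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h$ be the Hamiltonian of a spherical mixed $p$-spin glass in dimension $N$. We study the exponential growth rate, as $N\to\infty$, of the typical number of local maxima of $h$ above a given level. For every mixture, we bound this rate by the Legendre transform of a constrained Crisanti--Sommers formula, throughout the range in which the formula describes stable maxima. We show that the bound is attained under an explicit one-variable condition. The condition is verified for the $p$-spin model in a Gaussian external field, and for two-term mixtures with two-step replica symmetry breaking. In these models the quenched complexity is strictly smaller than the annealed one. To our knowledge, this is the first rigorous computation of a quenched complexity of a spherical spin glass in such a situation.
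\end{abstract}

\noindent{\small{\bf Keywords}: Gaussian random fields, Kac--Rice formula, local maxima, quenched complexity, spherical spin glass, replica symmetry breaking.}

\noindent{\small{\bf Mathematics Subject Classification}: 60G15, 60G60, 60G70, 82B44.}

\section{Introduction}

For a smooth Gaussian field on a high-dimensional sphere, the number of local maxima above a given level often grows exponentially with the dimension. The growth rate is called the complexity. It is a basic quantity in the theory of spin glasses and in the study of non-convex optimization. The Kac--Rice formula gives the rate of the \emph{expected} number, the annealed complexity; see Fyodorov \cite{F04}, Auffinger, Ben Arous and \v{C}ern\'y \cite{ABC}, Auffinger and Ben Arous \cite{AB}, and Belius and Schmidt \cite{BS}. The rate of the \emph{typical} number, the quenched complexity, is much less understood. Subag \cite{S17} showed by a second moment computation that the two rates agree for pure models. This was refined in \cite{AG,SZ} and extended to nearly pure mixtures in \cite{BSZ} and to bipartite models in \cite{Kiv}. However, a first moment is often dominated by rare samples, and then this method cannot apply. McKenna and Wu \cite{MW} recently remarked that they know of no spherical spin glass whose quenched complexity has been computed rigorously when it differs from the annealed one.

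Physicists have treated this situation with the replica method. Cavagna, Garrahan and Giardina \cite{CGG} and Ros et al.\ \cite{RBBC} studied the $p$-spin model with an external field or a spike. For general mixtures, the complexity of stable maxima is predicted to be a Legendre transform of the Parisi functional with respect to its last breaking parameter. This is the so-called supersymmetric solution; see Monasson \cite{Mon}, Crisanti and Leuzzi \cite{CL}, and Kent-Dobias and Kurchan \cite{KK}.

Our objective is to prove a variational form of this prediction. Theorem \ref{thm:upper} gives the upper bound for every mixture. Theorem \ref{thm:equal} gives the matching lower bound under the condition ({\bf H}3) below, with no restriction on the number of steps of replica symmetry breaking. Theorem \ref{thm:energy} identifies the quenched complexity as a function of the energy, and shows that it lies strictly below the annealed one unless the minimizer is trivial. For the $p$-spin model in a field, the result covers all energies from the ground state down to the threshold at which the maxima become marginal. We do not treat energies below that threshold, and we do not know whether ({\bf H}3) can be removed.

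The method shares its Kac--Rice count of constrained local maxima with the work of Cheng and Xiao \cite{CX} on joint excursion probabilities. They bound a joint excursion event by the number of tuples of constrained local maxima on a product of faces. They evaluate this number by the Kac--Rice formula, and control it through a linear combination of the heights. We attach to every local maximum such a tuple, formed by the maximizers of $h$ on a tower of smaller spheres, and give their heights \emph{negative} coefficients. This suppresses the rare samples, and the resulting first moment is sharp.

Several ingredients are borrowed. Ancestors of a configuration inside the ball are central in the work of Subag \cite{S24}, Huang and Sellke \cite{HS}, and Dembo and Subag \cite{DS}. Conditioning a first moment on an auxiliary point appears in Ding and Sun \cite{DiS}. The use of a planted model to locate the states that carry a Gibbs measure follows El Alaoui, Montanari and Sellke \cite{EMS}.

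Section \ref{sec:not} introduces the model and the assumptions, and Section \ref{sec:main} states the results. The proofs are outlined in Section \ref{sec:plan}, prepared in Sections \ref{sec:KR} and \ref{sec:low}, and completed in Section \ref{sec:proof}. Section \ref{sec:ex} treats the two families of examples.

\section{Notations and assumptions}\label{sec:not}

Let $\xi(q)=\sum_{p\ge1}\gamma_p^2q^p$ be a polynomial with $\gamma_p\ne0$ for some $p\ge3$, and put $\sigma^2=\xi''(1)$. With i.i.d.\ standard Gaussian coefficients $\omega$, let
\[
h(x)=N^{-1/2}\sum_{p}\gamma_p\sum_{i_1,\dots,i_p=1}^N\omega_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\R^N .
\]
Thus $\E\{h(x)h(y)\}=\xi(x\cdot y)/N$, and $Nh$ on the unit sphere is the usual Hamiltonian. The term $p=1$ is a Gaussian external field. The symbols $\nabla$ and $\nabla^2$ denote Euclidean derivatives, and ``w.h.p.'' means with probability tending to one as $N\to\infty$. Let $\mathcal M$ be the set of local maxima of $h$ on the unit sphere, and define
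\[
\mathcal N(E)=\#\{x\in\mathcal M:h(x)\ge E\},\qquad Z(m)=\sum_{x\in\mathcal M}e^{mNh(x)} .
\]

Fix $m>0$. For $\Delta>0$ and a measure $\nu$ on $[0,1]$ of total mass $m$, let
\[
\bar q=1+\frac\Delta m,\qquad \zeta(q)=\nu([0,q]),\qquad \hz(q)=\int_q^{\bar q}\zeta(s)\,ds\quad(0\le q\le\bar q),
\]
so that $\hz(1)=\Delta$. Define
\begin{equation}\label{eq:Q}
\cQ(\nu,\Delta)=\frac12\Big(\xi'(1)\Delta+\int_0^1\xi'\zeta\,dq+\int_0^1\frac{dq}{\hz}\Big),\qquad
\cP(m)=\min_{\nu,\Delta}\cQ(\nu,\Delta).
\end{equation}
This is the zero-temperature Crisanti--Sommers problem with the additional constraint $\zeta\le m$. From now on $(\nu,\Delta)$ denotes the minimizer, and
\begin{gather*}
g(q)=\int_0^q\Big(\xi'(s)-\int_0^s\frac{dt}{\hz(t)^2}\Big)ds\quad(0\le q<\bar q),\\
E(m)=\xi'(1)\Delta+\int_0^1\xi'\zeta\,dq,\qquad \Sigma(m)=m\{\cP(m)-E(m)\},\qquad r(m)=\frac1\Delta+\sigma^2\Delta .
\end{gather*}

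\begin{proposition}\label{prop:KKT}
The minimizer is unique, and $\hz$ depends continuously on $m$. The minimizer is characterized by two conditions: $g'(1)=0$, and $g=\max_{[0,1]}g$ on $\supp\nu$. In particular,
\[
g'(q)=0\quad\text{and}\quad\xi''(q)\hz(q)^2\le1\qquad\text{for }q\in\supp\nu\cap(0,1).
\]
Moreover, $\Sigma(m)=\frac{m^2}2\{\max_{[0,1]}g-g(1)\}$.
\end{proposition}

\begin{proof}
We have $2\cQ=\xi'(0)\hz(0)+\int_0^1(\xi''\hz+1/\hz)\,dq$. This is strictly convex in the $m$-Lipschitz function $\hz$, and it tends to infinity as $\Delta\to0$ or $\Delta\to\infty$. Existence, uniqueness and continuity follow by compactness. The derivative of $2\cQ$ in $\Delta$ is $g'(1)$. Its derivative in a direction $\nu'-\nu$ is $\int\{g(1)-g(s)\}(\nu'-\nu)(ds)$. This gives the characterization. Finally,
\[
m\Big\{g(1)-\max_{[0,1]}g\Big\}=\int_0^1g'\zeta\,dq=\int_0^1\xi'\zeta\,dq-\int_0^1\frac{\hz-\Delta}{\hz^2}\,dq=E(m)-\int_0^1\frac{dq}{\hz},
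\]
and the last expression equals $2\{E(m)-\cP(m)\}$.
\end{proof}

We use the following conditions on $m$.
\begin{itemize}
\item[({\bf H}1)] $\Sigma(m)>0$.
\item[({\bf H}2)] $\sigma\Delta<1$.
\item[({\bf H}3)] $g(q)\le g(1)$ for all $q\in[1,\bar q)$.
\end{itemize}
Condition ({\bf H}1) says that the constraint $\zeta\le m$ is active. It implies $q_*:=\max\supp\nu<1$. Condition ({\bf H}2) says that the maxima are stable: their radial derivative $r(m)$ exceeds the spectral edge $2\sigma$ of the Hessian. Condition ({\bf H}3) holds, for instance, if $\xi''\hz^2\le1$ on $[1,\bar q]$. It is checked for concrete models in Section \ref{sec:ex}.

We rely on two known formulas. In both, the convergence is in probability.

\smallskip\noindent\emph{Ground state} \cite{CS,JT,HS}. For $q>0$,
\begin{equation}\label{eq:GS}
\max_{|a|^2=q}h(a)\longrightarrow\inf\frac12\Big(\xi'(q)\hat\alpha(q)+\int_0^q\xi'\alpha\,ds+\int_0^q\frac{ds}{\hat\alpha}\Big).
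\end{equation}
The infimum is over nondecreasing integrable $\alpha\ge0$ and $\hat\alpha(q)>0$, with $\hat\alpha'=-\alpha$. For $q=1$ we call the limit $E_\gs$.

\smallskip\noindent\emph{Free energy} \cite{Tal,Chen,HS}. Let $\tilde h$ be the field with mixture $\tilde\xi$. Let $\alpha$ be a distribution function with $\alpha(t_0)=1$ for some $t_0<1$, and put $\hat\alpha(t)=\int_t^1\alpha$. Suppose that the measure $d\alpha$ is supported on the maximizers in $[0,1)$ of $t\mapsto\int_0^t\{\tilde\xi'(s)-\int_0^s\hat\alpha^{-2}\}ds$. Then, for the uniform probability measure $\mu$ on the unit sphere,
\begin{equation}\label{eq:CS}
\frac1N\log\int e^{N\tilde h}d\mu\longrightarrow\frac12\Big(\int_0^1\tilde\xi'\alpha\,dt+\int_0^{t_0}\frac{dt}{\hat\alpha}+\log(1-t_0)\Big).
\end{equation}

\section{Main results}\label{sec:main}

The first result holds for every mixture.

\begin{theorem}\label{thm:upper}
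Suppose that $m$ satisfies $({\bf H}1)$ and $\sigma\Delta\le1$. Then for every $\epsilon>0$, w.h.p.,
\[
Z(m)\le e^{N(m\cP(m)+\epsilon)}\qquad\text{and hence}\qquad \mathcal N(E(m))\le e^{N(\Sigma(m)+\epsilon)} .
\]
\end{theorem}

For $\eta>0$, let $\mathcal M_\eta$ be the set of $x\in\mathcal M$ with $|h(x)-E(m)|\le\eta$ and $|x\cdot\nabla h(x)-r(m)|\le\eta$.

\begin{theorem}\label{thm:equal}
Suppose that $m$ satisfies $({\bf H}1)$, $({\bf H}2)$ and $({\bf H}3)$. Then for all $\epsilon,\eta>0$, w.h.p., $\#\mathcal M_\eta\ge e^{N(\Sigma(m)-\epsilon)}$. Consequently, $N^{-1}\log Z(m)\to m\cP(m)$ in probability.
\end{theorem}

When the conditions hold on an interval, we obtain the complexity as a function of the energy.

\begin{theorem}\label{thm:energy}
Suppose that $({\bf H}1)$, $({\bf H}2)$ and $({\bf H}3)$ hold for all $m$ in an open interval $J$. Let $E$ be an interior point of the interval $E(J)=\{E(m):m\in J\}$. Then, in probability and in $L^1$,
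\[
\frac1N\log\{1+\mathcal N(E)\}\longrightarrow\Sigma_{\rm q}(E):=\min_{m\in J}\{m\cP(m)-mE\}>0 .
\]
If moreover no $m\in J$ has $\nu$ concentrated at $0$, then
\[
\Sigma_{\rm q}(E)<\liminf_{N\to\infty}\frac1N\log\E\{\mathcal N(E)\}.
\]
\end{theorem}

\section{Plan of the proofs}\label{sec:plan}

Fix $m$ with ({\bf H}1) and $\sigma\Delta\le1$. The positive constants $c,C$, and the constants in $O(\cdot)$, depend only on $\xi$ and $m$. The terms $o(1)$ and $o(N)$ are deterministic and may depend on all fixed parameters.

We first discretize $\nu$. Given a small $\ep>0$, cut $[0,1]$ into closed intervals of length at most $\ep$. In each interval that meets $\supp\nu$, mark the smallest and the largest point of the support. Let $q_1<\dots<q_{n-1}$ be the positive marked points, and put $q_0=0$, $q_n=1$ and $q_{n+1}=\bar q$. Each interval $(q_{j-1},q_j)$ is then $\nu$-null or has length at most $\ep$. Define
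\begin{gather*}
\delta_j=q_j-q_{j-1},\qquad\Delta_j=\hz(q_j),\qquad m_j=(\Delta_{j-1}-\Delta_j)/\delta_j,\\
\pi_j=\xi'(q_j)-\xi'(q_{j-1}),\qquad\theta_j=\xi(q_j)-\xi(q_{j-1})-\delta_j\xi'(q_{j-1}),
\end{gather*}
where $\xi'(q_0)$ is read as $0$. Then $m_1\le\dots\le m_n=m_{n+1}=m$, $\Delta_n=\Delta$ and $\Delta_{n+1}=0$.

By Proposition \ref{prop:KKT}, $\pi_j=\int_{q_{j-1}}^{q_j}\hz^{-2}$ for $j\le n$. This equals $\delta_j/(\Delta_{j-1}\Delta_j)$ when $\hz$ is affine on the interval. Hence, for $1\le j\le n$,
\begin{equation}\label{eq:z}
\xi''(q_j)\Delta_j^2\le1,\qquad z_j:=\frac{\pi_j\Delta_{j-1}\Delta_j}{\delta_j}\quad\text{satisfies}\quad|z_j-1|\le C\min(\delta_j,\ep).
\end{equation}
Let $\hz_\ep$ be the linear interpolation of the values $\Delta_j$. Put $E_0=0$ and
\[
E_j=\frac12\sum_{i\le j}\Big(m_i\theta_i+\pi_i\Delta_i+\int_{q_{i-1}}^{q_i}\frac{dq}{\hz_\ep}\Big),\qquad1\le j\le n.
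\]
Summation by parts shows that $E_j$ is the functional in \eqref{eq:GS} at $q=q_j$ and $\hat\alpha=\hz_\ep$. Therefore $E_n\le\cP(m)+C\ep$, and w.h.p.
\begin{equation}\label{eq:gsj}
\max_{|a|^2=q_j}h(a)\le E_j+o(1),\qquad1\le j<n .
\end{equation}

A \emph{chain} of length $\ell\in\{n,n+1\}$ is a tuple $\mathbf a=(a_1,\dots,a_\ell)$ of vectors in $\R^N$ with $a_i\cdot a_j=q_{i\wedge j}$. We write $x=a_n$, and $y=a_{n+1}$ if $\ell=n+1$. The $j$th \emph{face} of the chain is the sphere
\[
S_j=\{a:|a|^2=q_j,\ a\cdot a_i=q_j\text{ for }j<i\le\ell\}.
\]
For $j<\ell$ its squared radius is $q_j\delta_{j+1}/q_{j+1}$. The chain is \emph{maximal} if $a_j$ is a local maximum of $h$ on $S_j$ for every $j\le n$. Let $c_\ell=m$ and $c_j=m_j-m_{j+1}\le0$ for $j<\ell$. The \emph{weight} of the chain is
\[
W(\mathbf a)=\exp\Big\{mNh(a_\ell)+N\sum_{j<n}c_j\{h(a_j)-E_j\}\Big\}.
\]

Every $x\in\mathcal M$ is the end of a maximal chain of length $n$: take successively global maximizers on $S_{n-1},\dots,S_1$. In the same way, every $y$ with $|y|^2=\bar q$ is the end of a maximal chain of length $n+1$. On the event \eqref{eq:gsj},
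\begin{equation}\label{eq:key}
e^{mNh(a_\ell)}\le e^{o(N)}W(\mathbf a).
\end{equation}

The upper bound follows from \eqref{eq:key} and the expected total weight of the chains of length $n$. For the lower bound we use chains of length $n+1$, in three steps.
\begin{itemize}
\item[(i)] Their expected total weight matches the free energy on the sphere $|y|^2=\bar q$, which is known from \eqref{eq:CS}.
\item[(ii)] Hence a typical Gibbs sample $y$ has a typical chain, and its point $x$ is close to a true local maximum.
\item[(iii)] The band around one local maximum carries at most a fraction $e^{-N\Sigma(m)+o(N)}$ of the Gibbs measure, apart from a negligible set of maxima.
\end{itemize}

\section{Estimation of the expected weight of chains}\label{sec:KR}

\subsection{Auxiliary results on Hessian determinants}

Let $L_s(\rho)$ be the integral of $\log(\rho-\lambda)$ against the semicircle law on $[-2s,2s]$. For $\rho\ge2s$, the derivative $d=L_s'(\rho)$ is the root of $\rho=s^2d+1/d$ in $(0,1/s]$, and $L_s(\rho)=s^2d^2/2-\log d$. It follows that
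\begin{equation}\label{eq:L}
L_s(\rho)=\min_{0<d\le1/s}\{d\rho-s^2d^2/2-\log d-1\}.
\end{equation}

\begin{lemma}\label{lem:det}
There are events $\Omega_N$, invariant under rotations of $h$, with $\P(\Omega_N)\to1$, on which the following hold.
\begin{itemize}
\item[(a)] The bound \eqref{eq:gsj} holds, and the first three derivatives of $h$ have operator norm at most $C$ on the ball $|a|^2\le\bar q$.
\item[(b)] Let $j\le n$ and $|a|^2=q_j$. Let $V$ be a subspace of bounded codimension, and let $\rho$ be bounded. If $A=\rho I-\nabla^2h(a)|_V$ is positive semi-definite, then, uniformly,
\[
N^{-1}\log\det A\le\Delta_j\rho-\xi''(q_j)\Delta_j^2/2-\log\Delta_j-1+o(1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The derivative bounds follow from the usual net estimate for the norm of a Gaussian tensor. For (b) we argue as in \cite{S21}. For fixed $a$, the matrix $\nabla^2h(a)|_{a^\perp}$ is a GOE matrix with off-diagonal variance $s^2/N$, where $s^2=\xi''(q_j)$. Its spectral measure leaves a fixed neighborhood of the semicircle law with probability at most $e^{-c'N^2}$ for some $c'>0$ \cite{GZ}. A net of exponential size and the bound on the third derivative make the convergence uniform in $a$. By interlacing, it also holds on $V$.

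Now $A\succeq0$ forces $\rho\ge2s-o(1)$. Truncating the logarithm from below gives $N^{-1}\log\det A\le L_s(\rho\vee2s)+o(1)$. We conclude by \eqref{eq:L} with $d=\Delta_j$, which is allowed by \eqref{eq:z}.
\end{proof}

\subsection{A Gaussian computation}

Fix a chain and let $U$ be its linear span. Put $a_0=0$. The vectors $d_j=a_j-a_{j-1}$ are orthogonal, with $|d_j|^2=\delta_j$. The basis of $U$ dual to $(a_j)$ is
\[
b_j=d_j/\delta_j-d_{j+1}/\delta_{j+1}\quad(j<\ell),\qquad b_\ell=d_\ell/\delta_\ell .
\]
Define
\[
\Lambda=\sum_{j\le\ell}\{c_jh(a_j)+\Delta_j\,b_j\cdot\nabla h(a_j)\},\qquad w(u)=N\,{\rm Cov}(\Lambda,h(u)),\qquad\|w\|^2=N\,{\rm Var}(\Lambda).
\]
Explicitly,
\begin{equation}\label{eq:w}
w(u)=\sum_{j\le\ell}\{c_j\xi(u\cdot a_j)+\Delta_j\xi'(u\cdot a_j)\,u\cdot b_j\}.
\end{equation}

\begin{lemma}\label{lem:w}
We have $w(x)=E(m)+O(\ep)$, $|\nabla w(x)-r(m)x|\le C\ep$, and
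\[
\|w\|^2=\sum_{j\le\ell}\{m_j^2\theta_j+2m_j\pi_j\Delta_j+\pi_j\Delta_j^2/\delta_j+\xi''(q_j)\Delta_j^2\}.
\]
\end{lemma}

\begin{proof}
Since $\sum_{j\ge k}c_j=m_k$ and $\Delta_i-\Delta_{i-1}=-m_i\delta_i$, we have
\[
X_k:=\sum_{j\ge k}c_ja_j=m_ka_k+\sum_{i>k}m_id_i,\qquad Y_k:=\sum_{j\ge k}\Delta_jb_j=\frac{\Delta_k}{\delta_k}d_k-\sum_{i>k}m_id_i .
\]
Using $\xi'(q_{i\wedge j})=\sum_{k\le i\wedge j}\pi_k$ and the duality of the two bases, we get
\[
\|w\|^2=\sum_km_k^2\{\xi(q_k)-\xi(q_{k-1})\}+\sum_k\pi_k(|X_k+Y_k|^2-|X_k|^2)+\sum_k\xi''(q_k)\Delta_k^2 .
\]
Here $|X_k+Y_k|^2-|X_k|^2=2m_k\Delta_k+\Delta_k^2/\delta_k-\sum_{i>k}m_i^2\delta_i$. This gives the formula for $\|w\|^2$. Next,
\[
w(x)=\xi'(1)\Delta+\sum_{k\le n}m_k\{\xi(q_k)-\xi(q_{k-1})\}=E(m)+O(\ep).
\]
Finally, $\nabla w(x)=\sigma^2\Delta x+\sum_{k\le n}\pi_k(X_k+Y_k)$. For $i\le n$, the coefficient of $d_i$ in the last sum is
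\[
\frac{z_i}{\Delta_{i-1}}+\sum_{k=i}^nz_k\Big(\frac1{\Delta_k}-\frac1{\Delta_{k-1}}\Big)=\frac1\Delta+O(\ep).\qedhere
\]
\end{proof}

\subsection{The Kac--Rice bound}

Let $F=(F_1,\dots,F_n)$, where $F_j$ is the gradient at $a_j$ of $h$ restricted to $S_j$. Let $w_0$ be the function associated with $\E\{\Lambda|F\}$ in the same way as $w$ is associated with $\Lambda$. Let $\widetilde\P$ be the law of $h$ conditioned on $F=0$ and then tilted by $e^{N\Lambda}$. Under $\widetilde\P$, the field is Gaussian with mean $w-w_0$ and with the conditional covariance.

Let $\mu$ now denote the uniform probability measure on the sphere $|y|^2=\bar q$, and put
\[
\tau=m^2\theta_{n+1}/2,\qquad\mathcal F=m\cP(m)+\tau+\tfrac12\log(1-1/\bar q).
\]

\begin{proposition}\label{prop:KR}
In the following, the sums run over maximal chains. For $\ell=n$,
\[
\E\Big\{\one_{\Omega_N}\sum_{\mathbf a}W(\mathbf a)\Big\}\le e^{N(m\cP(m)+C\ep+o(1))}.
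\]
For $\ell=n+1$ and every rotation invariant set $\mathcal B$ of pairs $(h,\mathbf a)$,
\[
\E\Big\{\one_{\Omega_N}\int\mu(dy)\sum_{\mathbf a:\,a_{n+1}=y}W(\mathbf a)\one_{\mathcal B}\Big\}\le e^{N(\mathcal F+C\ep-\|w_0\|^2/2+o(1))}\,\widetilde\P(\mathcal B).
\]
\end{proposition}

\begin{proof}
Expand $h(u+v)$, with $u\in U$ and $v\in U^\perp$, by its degree in $v$. The parts of different degrees are independent. We use this fact repeatedly.

The components of $F$ along $U^\perp$ form $N-\ell$ independent Gaussian vectors in $\R^n$. Each has covariance matrix $(\xi'(q_{i\wedge j})/N)_{i,j}$, of determinant $N^{-n}\prod_{j\le n}\pi_j$. The remaining components are, up to a fixed linear change, $b_i\cdot\nabla h(a_j)$ for $i<j\le n$. These are nondegenerate. Indeed, for $p\ge3$ the derivatives $a_i\cdot\nabla h(a_j)$ involve the coefficients of the distinct monomials $t_j^{p-1}t_i$ in $h(\sum t_ia_i)$. After multiplication by $\sqrt N$, their law does not depend on $N$. Hence $F$ is nondegenerate, and its density at zero is
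\[
e^{o(N)}\prod_{j\le n}(N/2\pi\pi_j)^{N/2}.
\]

The space of chains, with $y$ fixed if $\ell=n+1$, is a tower of spheres with fibers $S_n,\dots,S_1$. Since $F_j$ depends only on $a_j,\dots,a_\ell$, the derivative of $F$ is block triangular. At a zero of $F$, we have $\nabla h(a_j)\in\rho_ja_j+{\rm span}(a_{j+1},\dots,a_\ell)$ with $\rho_j=b_j\cdot\nabla h(a_j)$. Up to sign, the diagonal blocks are $A_j=\rho_jI-\nabla^2h(a_j)$, restricted to the tangent space of $S_j$. For a maximal chain, $A_j\succeq0$.

We apply the Kac--Rice formula with weights \cite[Theorem 6.4]{AW}. Both sides of that formula are measures in $(h,\mathbf a)$, so nonnegative measurable weights are allowed. By rotation invariance, the expectation to be bounded equals
\begin{equation}\label{eq:KR}
\prod_{j\le n}{\rm Vol}(S_j)\cdot p_F(0)\cdot\E\Big\{W(\mathbf a)\one_{\Omega_N\cap\mathcal B}\one_{\{\mathbf a\text{ maximal}\}}\prod_{j\le n}\det A_j\,\Big|\,F=0\Big\},
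\end{equation}
where $\mathcal B$ is the whole space if $\ell=n$.

The product of the squared radii of the faces is $\prod_{j\le n}\delta_j$ if $\ell=n$. It has the extra factor $1-1/\bar q$ if $\ell=n+1$. Thus the first two factors in \eqref{eq:KR} contribute the exponent $\frac12\sum_{j\le n}\{1+\log(\delta_j/\pi_j)\}$, plus $\frac12\log(1-1/\bar q)$ in the second case.

Bound the determinants by Lemma \ref{lem:det}(b), and then drop $\Omega_N$ and the maximality. The random part of the exponent becomes $N\Lambda$, and
\[
\E\{e^{N\Lambda}\one_{\mathcal B}\,|\,F=0\}=e^{N(\|w\|^2-\|w_0\|^2)/2}\,\widetilde\P(\mathcal B).
\]
Insert Lemma \ref{lem:w}. The terms $\xi''(q_j)\Delta_j^2$ cancel. The index $n+1$, if present, contributes $\tau$. Each index $j\le n$ contributes
\begin{equation}\label{eq:K}
\frac12\Big(m_j^2\theta_j+2m_j\pi_j\Delta_j+\frac{\pi_j\Delta_j^2}{\delta_j}-1-\log\frac{\pi_j\Delta_j^2}{\delta_j}\Big)=m_j(E_j-E_{j-1})+\frac{z_j-1-\log z_j}2 .
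\end{equation}
For this identity we used $z_j=\pi_j\Delta_j^2/\delta_j+m_j\pi_j\Delta_j$ and $m_j\int_{q_{j-1}}^{q_j}dq/\hz_\ep=\log(\Delta_{j-1}/\Delta_j)$.

The terms $z_j-1-\log z_j$ sum to $O(\ep)$ by \eqref{eq:z}. Adding the deterministic part of the exponent of $W$ to the other terms, we obtain
\[
\sum_{j\le n}m_j(E_j-E_{j-1})-\sum_{j<n}c_jE_j=mE_n\le m\cP(m)+C\ep .\qedhere
\]
\end{proof}

\section{Estimation of the exceptional terms in the lower bound}\label{sec:low}

In this section we assume ({\bf H}1), ({\bf H}2) and ({\bf H}3). We write $r=r(m)$ and $\delta=\bar q-1$.

Apply \eqref{eq:CS} with $\tilde\xi(t)=m^2\xi(\bar qt)$, $\alpha(t)=\zeta(\bar qt)/m$ and $t_0=1/\bar q$. The function in the support condition is $m^2g(\bar qt)$, so that condition holds by Proposition \ref{prop:KKT} and ({\bf H}3). A change of variables gives
\begin{equation}\label{eq:F}
\frac1N\log\int e^{mNh(y)}\mu(dy)\longrightarrow\mathcal F\quad\text{in probability}.
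\end{equation}

\subsection{Atypical chains}

Take $\ell=n+1$. For $\eta,\kappa>0$, let $\mathcal B_\eta$ be the set on which at least one of the following inequalities fails:
\begin{equation}\label{eq:good}
|h(x)-E(m)|\le\eta,\qquad|\nabla h(x)-rx|\le\eta,\qquad\lambda_{\max}(\nabla^2h(x)|_{x^\perp})\le r-\kappa .
\end{equation}

\begin{lemma}\label{lem:hess}
There are $\kappa,c>0$, depending only on $\xi$ and $m$, with the following property. For small $\eta$ and $\ep\le c\eta^2$, we have $\widetilde\P(\mathcal B_\eta)\le e^{-c\eta^2N}$ for large $N$.
\end{lemma}

\begin{proof}
Use Proposition \ref{prop:KR} with $\mathcal B$ the whole space, together with \eqref{eq:key} and Markov's inequality. Comparison with \eqref{eq:F} gives $\|w_0\|^2\le C\ep$; note that $\|w_0\|$ does not depend on $N$. By the Cauchy--Schwarz inequality, $w_0$ and its first two derivatives are $O(\sqrt\ep)$ at $x$.

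Under $\widetilde\P$, the vector $\nabla h(x)$ lies in the plane spanned by $x$ and $y$. Its coordinates and $h(x)$ have variances at most $C/N$. Lemma \ref{lem:w} therefore takes care of the first two inequalities in \eqref{eq:good}.

The largest eigenvalue in \eqref{eq:good} is a $CN^{-1/2}$-Lipschitz function of the underlying standard Gaussian variables. By Gaussian concentration, it suffices to show that it is at most $r-2\kappa$ with $\widetilde\P$-probability tending to one.

Write $x^\perp=(U\cap x^\perp)\oplus U^\perp$. The three blocks of $\nabla^2h(x)$ are independent, and they are as follows.
\begin{itemize}
\item The block on $U^\perp$ is a GOE matrix with spectral edge $2\sigma<r$.
\item The block on $U\cap x^\perp$ has bounded size. It converges to its mean, which is $\nabla^2w(x)+O(\sqrt\ep)$.
\item The off-diagonal block maps $u\in U\cap x^\perp$ to a vector of $U^\perp$ with i.i.d.\ centered coordinates of variance $\mathcal V(u)/N$.
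\end{itemize}
To compute $\mathcal V$, put $t_j=a_j\cdot u$ and $s_j=\xi''(q_j)t_j$, so that $t_0=t_n=0$. For a unit vector $e\in U^\perp$, the variable $e\cdot\nabla^2h(x)u$ has unconditional variance $\sigma^2|u|^2/N$. Its covariance with $e\cdot\nabla h(a_j)$ is $s_j/N$ for $j\le n$. Conditioning on $F=0$ gives
\[
\mathcal V(u)=\sigma^2|u|^2-\sum_{j\le n}(s_j-s_{j-1})^2/\pi_j .
\]
For $\rho>2\sigma$, the Schur complement of the GOE block in $\rho I-\nabla^2h(x)$ thus converges in probability to the quadratic form
\[
\rho|u|^2-u\cdot\nabla^2w(x)u-L_\sigma'(\rho)\mathcal V(u)+O(\sqrt\ep)|u|^2 .
\]
We have $L_\sigma'(r)=\Delta$ and $0\le\mathcal V(u)\le\sigma^2|u|^2$. By continuity in $\rho$, it is enough to prove that
\begin{equation}\label{eq:S}
\mathcal S(u):=\frac{|u|^2}\Delta-u\cdot\nabla^2w(x)u+\Delta\sum_{j\le n}\frac{(s_j-s_{j-1})^2}{\pi_j}\ge c|u|^2,
\end{equation}
with $c$ independent of $\ep$.

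For sequences, put $\langle t,t'\rangle=\sum_{j=1}^n(t_j-t_{j-1})(t_j'-t_{j-1}')/\delta_j$, and let $\hat s_j=\Delta_js_j$. Then $|u|^2=\langle t,t\rangle+t_{n+1}^2/\delta$. By \eqref{eq:w} and summation by parts,
\[
u\cdot\nabla^2w(x)u=\sigma^2\Delta\,t_{n+1}^2/\delta+\sum_{j<n}c_js_jt_j+2\langle\hat s,t\rangle .
\]
Next, \eqref{eq:z} and the identity
\[
\Delta_{j-1}\Delta_j(s_j-s_{j-1})^2=(\hat s_j-\hat s_{j-1})^2+m_j\delta_j(\Delta_js_j^2-\Delta_{j-1}s_{j-1}^2)
\]
show that
\[
\sum_{j\le n}\frac{(s_j-s_{j-1})^2}{\pi_j}=\langle\hat s,\hat s\rangle+\sum_{j<n}c_j\Delta_js_j^2+O(\ep)|u|^2 .
\]
Put $\phi_j=1-\Delta\Delta_j\xi''(q_j)$ and $(\phi t)_j=\phi_jt_j$. Completing the square yields
\[
\mathcal S(u)=\frac{1-\sigma^2\Delta^2}{\Delta}\,\frac{t_{n+1}^2}\delta+\frac{\langle\phi t,\phi t\rangle}\Delta-\sum_{j<n}c_j\phi_j\xi''(q_j)t_j^2+O(\ep)|u|^2 .
\]
For $1\le j<n$, \eqref{eq:z} gives $\phi_j\ge1-\Delta/\Delta_j\ge1-\Delta/\hz(q_*)>0$. Also $\phi_n=1-\sigma^2\Delta^2>0$. Since $c_j\le0$, the third term of $\mathcal S(u)$, with its sign, is nonnegative. Finally, $|\phi_j-\phi_{j-1}|\le C\delta_j$ and $\max_{j\le n}(\phi_jt_j)^2\le\langle\phi t,\phi t\rangle$. These imply $\langle t,t\rangle\le C\langle\phi t,\phi t\rangle$, and \eqref{eq:S} follows for small $\ep$.
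\end{proof}

For a unit vector $x$, let $\mu_x$ be the uniform probability measure on $\{v\perp x:|v|^2=\delta\}$. Define
\[
h_x(v)=h(x+v)-h(x)-v\cdot\nabla h(x),\qquad B(x)=\int e^{mNh_x(v)}\mu_x(dv).
\]
For $x\in\mathcal M$ and $v\perp x$, the linear term in $h_x(v)$ vanishes.

\begin{proposition}\label{prop:wells}
For every small $\eta>0$, w.h.p.,
\[
\sum_{x\in\mathcal M_\eta}e^{mNh(x)}B(x)\ge e^{N(m\cP(m)+\tau-C\eta)}.
\]
\end{proposition}

\begin{proof}
Call $y$ good if it is the end of a maximal chain satisfying \eqref{eq:good}. Take $\ep$ to be a small multiple of $\eta^2$. By \eqref{eq:key}, Proposition \ref{prop:KR} and Lemma \ref{lem:hess}, w.h.p.\ the other points contribute at most $e^{N(\mathcal F-c\eta^2/4)}$ to the integral in \eqref{eq:F}. So w.h.p.\ the good points contribute at least $e^{N(\mathcal F-\eta)}$.

Suppose that $\Omega_N$ holds, that $y$ is good, and that $\eta$ is small. At the point $x$ of its chain, the spherical gradient has norm at most $\eta$, and the spherical Hessian is at most $-\kappa/2$. As the third derivative is bounded, there is a local maximum $x'$ within distance $C\eta$ of $x$. Then $x'\in\mathcal M_{C\eta}$ and $|x'\cdot y-1|\le C\eta$.

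The band $\{y:|x'\cdot y-1|\le C\eta\}$ has $\mu$-measure at most $(1-1/\bar q)^{N/2}e^{CN\eta}$. Moving its points to the set $\{x'\cdot y=1\}$ changes $h$ by at most $C\eta$. Hence the band contributes at most
\[
(1-1/\bar q)^{N/2}e^{CN\eta}e^{mNh(x')}B(x').
\]
Sum over $x'$, and replace $\eta$ by $\eta/C$.
\end{proof}

\subsection{Atypical bands}

Now take $\ell=n$. Let $\mu_U$ be the uniform probability measure on $\{v\in U^\perp:|v|^2=\delta\}$, and put $B_U=\int e^{mNh_x}d\mu_U$.

\begin{lemma}\label{lem:band}
For every $\epsilon>0$ there is $c_0>0$, independent of the chain, such that for large $N$,
\[
\E\big\{B_U\one_{\{B_U\ge e^{N(\tau+\epsilon)}\}}\big\}\le e^{N(\tau-c_0)} .
\]
\end{lemma}

\begin{proof}
On the unit sphere of $U^\perp$, the field $mh_x(\sqrt\delta\,\cdot)$ has mixture
\[
\tilde\xi(t)=m^2\{\xi(1+\delta t)-\xi(1)-\xi'(1)\delta t\}.
\]
Thus $\E\{B_U\}=e^{N\tau}$. Since $g'(1)=0$ and $\hz(q)=m(\bar q-q)$ for $q\ge1$, condition ({\bf H}3) gives
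\[
\tilde\xi(t)+t+\log(1-t)=m^2\{g(1+\delta t)-g(1)\}\le0 .
\]
By \eqref{eq:CS} with $\alpha\equiv1$, we get $X:=N^{-1}\log B_U\to\tau$ in probability. The change of dimension from $N$ to $N-n$ does not affect this limit.

Let $d\P^*=e^{-N\tau}B_U\,d\P$. This is a mixture of Gaussian shifts, and by rotation invariance all of them give $X$ the same law. Hence $\P^*\{|X-\E^*X|\ge s\}\le2e^{-cNs^2}$ for all $s>0$. On the other hand, for every $t>0$ and large $N$, we have $\P^*\{|X-\tau|\le t\}\ge e^{-Nt}/2$. These two bounds force $\E^*X\to\tau$. The concentration bound with $s=\epsilon/2$ now proves the lemma.
\end{proof}

\begin{proposition}\label{prop:bands}
For every $\epsilon>0$ there is $c_1>0$ such that, w.h.p.,
\[
\sum_{x\in\mathcal M}e^{mNh(x)}B(x)\one_{\{B(x)\ge e^{N(\tau+2\epsilon)}\}}\le e^{N(m\cP(m)+\tau-c_1)}.
\]
\end{proposition}

\begin{proof}
The difficulty is that $B(x)$ involves directions in $U$. We avoid them by choosing the chain orthogonal to a large sample from the band.

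\emph{Step 1: comparison of $B(x)$ and $B_U$.} Work on $\Omega_N$, and let $x\in\mathcal M$. Let $G_x(dv)=e^{mNh_x(v)}\mu_x(dv)/B(x)$, and let $\Pi_U$ be the orthogonal projection on $U$. Under $\mu_x$, the rescaled projection of $v$ on $U^\perp$ has law $\mu_U$, is independent of $\Pi_Uv$, and is within distance $2|\Pi_Uv|$ of $v$. As $h$ is Lipschitz, for every $\beta>0$,
\begin{equation}\label{eq:BU}
e^{-CN\beta}B_U\le\frac{B(x)\,G_x\{|\Pi_Uv|\le\beta\}}{\mu_x\{|\Pi_Uv|\le\beta\}}\le e^{CN\beta}B_U .
\end{equation}
Taking $\beta=N^{-1/4}$ gives $B_U\le e^{o(N)}B(x)$ for every chain ending at $x$.

Let $\mathbf v=(v_1,\dots,v_k)$ have law $G_x^{\otimes k}$, with $k$ fixed. By Chebyshev's inequality, with probability at least $3/4$,
\[
\Big\|\int vv^TG_x(dv)-\frac1k\sum_{i\le k}v_iv_i^T\Big\|_{\rm HS}\le\frac{2\delta}{\sqrt k}.
\]
In that case, every chain orthogonal to $\mathbf v$ satisfies $\int|\Pi_Uv|^2G_x(dv)\le2n\delta/\sqrt k$. Take $\beta^2=4n\delta/\sqrt k$. Then $G_x\{|\Pi_Uv|\le\beta\}\ge1/2$, and \eqref{eq:BU} gives $B(x)\le2e^{CN\beta}B_U$.

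\emph{Step 2: reduction to chains.} A $\mathbf v$-chain is a chain ending at $x$, orthogonal to $\mathbf v$, in which $a_j$ is a local maximum on $S_j\cap\mathbf v^\perp$ for each $j<n$. At least one such chain exists. Choose $k$ so large that $C\beta<\epsilon/2$. By Step 1 and \eqref{eq:key}, the sum in the proposition is at most
\begin{equation}\label{eq:marks}
e^{CN\beta+o(N)}\sum_{x\in\mathcal M}\int\mu_x^{\otimes k}(d\mathbf v)\sum_{\mathbf v\text{-chains}}W(\mathbf a)\,\Psi,\qquad
\Psi=B_U\one_{\{B_U\ge e^{N(\tau+\epsilon)}\}}\prod_{i\le k}\frac{e^{mNh_x(v_i)}}{B_U}.
\end{equation}

\emph{Step 3: the expectation.} Write the $v_i$ as rescaled projections on $x^\perp$ of independent uniform points. Apply the Kac--Rice formula with these points fixed, and then integrate over them. The proof of Proposition \ref{prop:KR} changes as follows. For $j<n$, the face $S_j$ keeps its radius and loses $k$ dimensions, and $F_j$ loses its components along $\mathbf v$. This alters the first two factors in \eqref{eq:KR} by $e^{o(N)}$, independently of $\mathbf v$. The formula for $\rho_j$ and the determinant bounds are unchanged.

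The factor $\Psi$ depends only on the part of $h$ of degree at least two in $U^\perp$. It is therefore independent of $(F,\Lambda)$, and its expectation factors out.

It remains to average over $\mathbf v$ given the chain. This conditional law is invariant under rotations of $U^\perp$. The Gram matrix $\Gamma$ of $\mathbf v/\sqrt\delta$ has density proportional to $(\det\Gamma)^{(N-k-2)/2}$. Under $\mu_U^{\otimes k}$, the exponent would be $(N-n-k-1)/2$. Since $\det\Gamma\le1$ and $\det\Gamma\to1$ in probability, the conditional law is at most $2\mu_U^{\otimes k}$ for large $N$. The product in $\Psi$ integrates to one against $\mu_U^{\otimes k}$. By Lemma \ref{lem:band}, the expectation of \eqref{eq:marks} on $\Omega_N$ is at most
\[
\exp\big\{N(m\cP(m)+\tau-c_0+C\ep+C\beta+o(1))\big\}.
\]
Choose first $\ep$, and then $k$, so that $C\ep+C\beta<c_0/2$. Markov's inequality completes the proof.
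\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
On $\Omega_N$, \eqref{eq:key} bounds $Z(m)$ by $e^{o(N)}$ times the total weight of the maximal chains of length $n$. Apply Proposition \ref{prop:KR} with $\ep$ small, and Markov's inequality. For the second claim, use $\mathcal N(E)\le e^{-mNE}Z(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equal}]
Fix $\epsilon>0$, and let $c_1$ be as in Proposition \ref{prop:bands}. Take $\eta$ so small that $C\eta<c_1$ in Proposition \ref{prop:wells}. Then, w.h.p., the points with $B(x)<e^{N(\tau+2\epsilon)}$ carry at least half of the sum in Proposition \ref{prop:wells}. Each of them contributes at most $e^{N(mE(m)+m\eta+\tau+2\epsilon)}$. Hence
\[
\#\mathcal M_\eta\ge\tfrac12e^{N(\Sigma(m)-2\epsilon-C\eta)}.
\]
Since $\mathcal M_\eta$ increases with $\eta$, and $\epsilon$ is arbitrary, the first claim follows. It implies $Z(m)\ge e^{N(m\cP(m)-\epsilon)}$ w.h.p.\ for every $\epsilon>0$. Theorem \ref{thm:upper} gives the reverse bound.
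\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
By Theorems \ref{thm:upper} and \ref{thm:equal}, $m'\cP(m')\ge\Sigma(m)+m'E(m)$ for all $m,m'\in J$, with equality when $m'=m$. So $m\cP(m)$ is convex on $J$, with the continuous subgradient $E(m)$. It follows that $\Sigma_{\rm q}$ is concave on $E(J)$, that $\Sigma_{\rm q}(E(m))=\Sigma(m)>0$, and that $-m$ is a supergradient of $\Sigma_{\rm q}$ at $E(m)$.

The upper bound on $\mathcal N(E)$ is Theorem \ref{thm:upper}. For the lower bound, apply Theorem \ref{thm:equal} with $E(m)$ slightly larger than $E$, and use the continuity of $\Sigma_{\rm q}$. Convergence in $L^1$ follows because $\E\{\#\mathcal M\}\le e^{CN}$.

For the comparison we recall the one-point Kac--Rice asymptotics \cite{AB,BS}. Let $I$ be the Legendre transform of
\[
(m',d)\mapsto\tfrac12\{m'^2\xi(1)+2m'd\,\xi'(1)+d^2(\xi'(1)+\sigma^2)\}.
\]
For $\rho>2\sigma$, consider the expected number of local maxima with $(h(x),x\cdot\nabla h(x))$ near $(E',\rho)$. As the neighborhood shrinks, its exponential rate tends to
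\[
A(E',\rho)=\tfrac12-\tfrac12\log\xi'(1)+L_\sigma(\rho)-I(E',\rho).
\]
This function is concave, and hence so is $A(E')=\sup_{\rho>2\sigma}A(E',\rho)$. Theorem \ref{thm:equal} and Markov's inequality give $A(E(m),r(m))\ge\Sigma(m)$ for $m\in J$. Thus $A\ge\Sigma_{\rm q}$ on $E(J)$. The annealed rate of $\mathcal N(E)$ is at least $A(E)$, by continuity of $A$ at $E$. So it suffices to exclude $A(E)=\Sigma_{\rm q}(E)$.

Assume this equality, and let $-m$ be a supergradient of $A$ at $E$. It is then also a supergradient of $\Sigma_{\rm q}$ at $E$. As $E$ is interior to $E(J)$, we get $m\in J$, and
\[
\sup_{E',\rho}\{A(E',\rho)+mE'\}=\Sigma_{\rm q}(E)+mE=m\cP(m).
\]
This supremum is attained at $(E(m),r(m))$, where $L_\sigma'(r(m))=\Delta$. By concavity, replacing $L_\sigma$ by its tangent line at $r(m)$ does not change it. By \eqref{eq:L} and Legendre duality, it therefore equals
\[
\tfrac12\{m^2\xi(1)+2m\Delta\xi'(1)+\Delta^2\xi'(1)-1-\log(\Delta^2\xi'(1))\}=m\cQ(\nu_0,\Delta)+\tfrac12(z-1-\log z).
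\]
Here $\nu_0$ is the point mass $m$ at $0$, and $z=\xi'(1)\Delta(\Delta+m)$. Since the minimizer is unique and $\nu\ne\nu_0$, the right side is strictly larger than $m\cP(m)$. This is a contradiction.
\end{proof}

\section{Examples}\label{sec:example}\label{sec:ex}

The unconstrained problem \eqref{eq:GS} at $q=1$ has a unique minimizer, with $\Delta>0$. It is characterized by $g'(1)=0$, $g\le g(1)$ on $[0,1]$, and $g=g(1)$ on $\supp\nu$; see \cite{CS,JT}. Denote its function $\zeta$ by $\zeta_\gs$.

Suppose that $\zeta_\gs$ equals a constant $m_\gs>0$ near $1$. Then it also solves \eqref{eq:Q} for $m=m_\gs$, with $E(m_\gs)=E_\gs$ and $\Sigma(m_\gs)=0$. For $m<m_\gs$, condition ({\bf H}1) holds, since otherwise the constrained minimizer would satisfy the unconstrained characterization.

If ({\bf H}2) and ({\bf H}3) hold on $J=(m_-,m_\gs)$, then $E(J)$ is a nondegenerate interval with right end $E_\gs$. Indeed, if $E(m)$ were constant on $J$, then so would be $\Sigma(m)$, whereas $\Sigma(m)$ is positive and tends to zero. The next lemma verifies the two conditions.

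\begin{lemma}\label{lem:H3}
In the above setting, suppose that the set $\mathcal I=\{q>0:(\xi''^{-1/2})''(q)<0\}$ is an interval or empty. Let $m\le m_\gs$, and suppose that $\mathcal I$ is empty or that $\nu$ is not a point mass. If $m=m_\gs$, then $({\bf H}2)$ holds. If $m<m_\gs$ and $({\bf H}2)$ holds, then $({\bf H}3)$ holds.
\end{lemma}

\begin{proof}
Let $f=\xi''^{-1/2}-\hz$, which has the sign of $-g''$. We have $g'(q_*)=g'(1)=0$ and $f(q_*)\ge0$, where $f(0)$ may be $+\infty$.

In both cases there are $q_*<s_1<s_2\le1$ with $f(s_1)<0<f(s_2)$. For $m<m_\gs$, take $s_2=1$; then $s_1$ exists because $\int_{q_*}^1g''=0$. For $m=m_\gs$, we have $g\le g(q_*)=g(1)$ on $[q_*,1]$. The function $g$ is not constant there, since $\xi''$ is a polynomial and $\hz$ is affine and nonconstant. So $g'$ passes from negative to positive values and then returns to zero, which gives $s_1$ and $s_2$.

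We claim that $f>0$ on $[s_2,\bar q)$. This proves both statements. The function $\hz$ is affine on $[q_*,\bar q]$, and $f$ has a negative local minimum at some $s_0\in(q_*,s_2)$. Hence $s_0\notin\mathcal I$. Suppose that $f(s_3)\le0$ for some $s_3>s_2$. Then $f$ is not convex on $[s_0,s_3]$, so $\mathcal I$ is nonempty and lies to the right of $s_0$. As $\hz$ is concave, $f$ is convex on $(0,s_0]$. Together with $f(s_0)<0\le f(q_*)$, this gives $f>0$ on $(0,q_*)$. Then $g$ is strictly increasing on $[0,q_*]$, and $\nu$ is a point mass. This contradicts the hypothesis.
\end{proof}

\subsection{The $p$-spin model in an external field}

Let $\xi(q)=\gamma^2q+q^p$ with $p\ge3$ and $0<\gamma^2<p(p-2)$. The last inequality says that $\xi'(1)<\xi''(1)$.

Here $\mathcal I$ is empty and $f$ is strictly convex, so $g''$ has at most two zeros. Also $0\notin\supp\nu$, because $g'(0)>0$. Two support points in $(0,1)$ would give four zeros of $g'$ in $(0,1]$, which is impossible. If $\zeta\equiv0$ on $[0,1)$, then $\xi'(1)\Delta^2=1$ and $g$ is maximal at $1$, which contradicts $\xi'(1)<\xi''(1)$. Therefore $\nu$ is a point mass at some $q\in(0,1)$, both for the unconstrained problem and for every $m<m_\gs$.

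By Lemma \ref{lem:H3}, ({\bf H}2) holds at $m_\gs$. It fails for small $m$, since $\Delta^2\to1/\xi'(1)$ as $m\to0$. Let $m_{\rm th}\in(0,m_\gs)$ be the largest $m<m_\gs$ at which $\sigma\Delta=1$. Lemma \ref{lem:H3} and Theorem \ref{thm:energy} give the following.

\begin{corollary}
For every $E\in(E(m_{\rm th}),E_\gs)$, the quenched complexity equals $\Sigma_{\rm q}(E)$, with $J=(m_{\rm th},m_\gs)$. It is positive and strictly smaller than the annealed complexity.
\end{corollary}

The equations $g'(q)=g'(1)=0$ give the answer in parametric form:
\begin{gather*}
\Delta_1=\sqrt{\frac q{\xi'(q)}},\qquad\Delta=\frac{1-q}{\Delta_1\{\xi'(1)-\xi'(q)\}},\qquad m=\frac{\Delta_1-\Delta}{1-q},\\
E=\xi'(1)\Delta+m\{\xi(1)-\xi(q)\},\qquad\Sigma_{\rm q}(E)=\frac12\Big(\frac{mq}{\Delta_1}+\log\frac{\Delta_1}\Delta-mE\Big).
\end{gather*}
For instance, for $\xi(q)=q+q^3$ the threshold corresponds to the root of $3q^3+3q=2$. Numerically, $E(m_{\rm th})\approx1.990$. At this energy $\Sigma_{\rm q}\approx2.6\times10^{-4}$, while the annealed rate $A$ is about $1.6\times10^{-3}$.

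\subsection{Two-term mixtures without a field}

Let $\xi(q)=\gamma_p^2q^p+\gamma_s^2q^s$ with $2\le p<s$. The second derivative of $\xi''^{-1/2}$ has the sign of $3\xi'''^2-2\xi''\xi''''$. Up to a power of $q$, this is a quadratic polynomial in $q^{s-p}$ with positive leading coefficient. Hence $\mathcal I$ is an interval or empty.

Moreover, $0\in\supp\nu$. Indeed, if $q'=\min\supp\nu>0$, then $g'$ is strictly convex on $[0,q']$ and vanishes at both ends. This gives $g(q')<g(0)$, a contradiction. So $\nu$ is a point mass only if it is concentrated at $0$.

\begin{corollary}
Suppose that $\zeta_\gs$ is constant near $1$ but not on $[0,1)$. Let $J=(m_-,m_\gs)$ be the largest interval of this form on which $({\bf H}2)$ holds and $\nu$ is not concentrated at $0$. Then $J$ is nonempty. For every $E\in(\inf E(J),E_\gs)$, the quenched complexity equals $\Sigma_{\rm q}(E)$. It is positive and strictly smaller than the annealed complexity.
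\end{corollary}

\begin{proof}
Both conditions hold at $m_\gs$, the first by Lemma \ref{lem:H3}. By the continuity of $\hz$ in $m$, they persist for $m$ slightly smaller. Lemma \ref{lem:H3} gives ({\bf H}3) on $J$, and Theorem \ref{thm:energy} applies.
\end{proof}

The hypothesis holds whenever the ground state has two-step replica symmetry breaking. Such two-term mixtures were constructed by Auffinger and Zeng \cite{AZ}, and the full phase diagram is described by Auffinger and Zhou \cite{AZh}. Thus the gap between the two complexities also occurs without an external field.

\end{document}
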